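\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Off}{\mathcal{H}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Strip}{\mathbb{S}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Vol}{Vol}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Limit shapes of geodesics in the lower tail]{Limit shapes of geodesics \\ in last passage percolation \\ conditioned on the lower tail}
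\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider last passage percolation with exponential weights in the $n\times n$ square, conditioned on the passage time being at most $\ell n$, where $\ell$ is smaller than the typical value $4$. Basu, Ganguly and Sly proved that the geodesic then does not concentrate around any deterministic curve.

We find its scaling limit for every $\ell\in(0,4)$. There is an explicit family of non-crossing curves, indexed by the unit interval, such that the rescaled geodesic converges in distribution to the curve with a uniformly random index. The limit law of the midpoint has an elementary density. The proof adapts the conservation of longitude which Ma\'slanka and \'Sniady discovered for sliding paths in random Young tableaux.
\end{abstract}

\maketitle

\section{Introduction}

This paper applies an idea from the theory of random Young tableaux to a question about large deviations in last passage percolation. Section~\ref{sec:lpp} contains the question and its answer. Section~\ref{sec:borrowed} explains where the method comes from.

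\subsection{Last passage percolation with a small passage time}\label{sec:lpp}

\subsubsection{The setup}

The sites $v=(v_1,v_2)$ of the square $\{1,\dots,n\}^2$ carry independent exponential weights $\omega_v$ with mean $1$. A \emph{path} goes from $(1,1)$ to $(n,n)$ by unit steps to the right or up, and its weight is the sum of the weights of its sites. The \emph{passage time} $G$ is the largest weight of a path. Almost surely it is attained by a single path, the \emph{geodesic}.

We write $D_k$ for the set of sites with $v_1+v_2=k$; each path visits each of the antidiagonals $D_2,\dots,D_{2n}$ once. For $s\in[0,2]$ we put $k(s)=\max(2,\lceil sn\rceil)$ and
\[
\Gamma_n(s)=\frac{v_1-v_2}{n},\qquad\text{where $v$ is the site of the geodesic on $D_{k(s)}$.}
\]
Typically $G/n$ is close to $4$ \cite{Rost} and $\Gamma_n$ is close to zero. Throughout the paper we fix $\ell\in(0,4)$ and study the conditional measure
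\[
\PP_n=\PP(\,\cdot\mid G\le L),\qquad L=\ell n,
\]
with expectation $\E_n$. We use the constants $\kappa$, $\beta$, $r$ given by
\[
\kappa=\frac{\ell}{4}=\tanh\beta,\qquad r=\frac{(1-\kappa)^2}{4\kappa}.
\]

\subsubsection{Why the lower tail?}

The study of geodesics under large deviations goes back to Deuschel and Zeitouni \cite{DZ}. For the Poissonian model they showed that an unusually large passage time leaves the geodesic near the diagonal, and they left the case of an unusually small passage time open.

The upper tail is now understood in detail. It is enough to raise the weights near one path, at the cost $e^{-\Theta(n)}$. Basu and Ganguly \cite{BG} found the transversal exponent $1/2$ in the exponential model, and Ganguly, Hegde and Zhang \cite{GHZ} obtained a Brownian bridge limit in the directed landscape. See \cite{BT} for recent work on the conditioned passage times.

In the lower tail all paths have to be slowed down at once. This costs $e^{-\Theta(n^2)}$ \cite{Joh00} and makes the weights dependent. Olla and Tsai \cite{OT} studied deviations of this order in the language of the exclusion process. For the geodesic, the main known result is due to Basu, Ganguly and Sly \cite{BGS}: in the exponential model, and in many others, the conditioned geodesic is not concentrated around any deterministic curve. Their theorem does not say what the geodesic does instead. To our knowledge neither the existence of a limit, nor the limit law of a single point of the geodesic, was known for any $\ell\in(0,4)$.

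\subsubsection{The main result 1: the limit of the geodesic}

In Section~\ref{sec:longitude} we define, by explicit equations depending on $\ell$, continuous functions $\Xi_\psi\colon[0,2]\to\R$ indexed by $\psi\in(0,1)$. Following \cite{MS} we call them \emph{meridians}. They vanish at $s=0$ and $s=2$, and for $0<s<2$ the value $\Xi_\psi(s)$ is strictly increasing in $\psi$.

\begin{theorem}\label{thm:main}
For each $\ell\in(0,4)$ there are functions $\psi_n$ of the weights, with values in $(0,1)$, such that for every $\varepsilon>0$
\[
\lim_{n\to\infty}\PP_n\Big\{\sup_{s\in[0,2]}\big|\Gamma_n(s)-\Xi_{\psi_n}(s)\big|>\varepsilon\Big\}=0.
\]
The law of $\psi_n$ under $\PP_n$ converges to the uniform law on $(0,1)$.
\end{theorem}

Thus all the macroscopic randomness of the geodesic is contained in one number. Its position on one antidiagonal in the bulk determines its whole shape.

\subsubsection{The main result 2: the midpoint}

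\begin{theorem}\label{thm:midpoint}
Under $\PP_n$ the midpoint $\Gamma_n(1)$ converges in distribution to the law on the interval $|d|\le\sqrt{1-\kappa^2}$ with the density
\[
\frac{2\kappa}{\pi(1-\kappa)^2}\left(\frac{\sqrt{1-\kappa^2-d^2}}{\kappa}-\arctan\frac{\sqrt{1-\kappa^2-d^2}}{\kappa}\right).
\]
\end{theorem}

In particular the geodesic keeps away from the corners $(1,n)$ and $(n,1)$. As $\ell\to4$ the support shrinks like $\sqrt{(4-\ell)/2}$, and the density rescaled to $[-1,1]$ tends to $\frac{8}{3\pi}(1-d^2)^{3/2}$. As $\ell\to0$ the density tends to the semicircle $\frac2\pi\sqrt{1-d^2}$. Both theorems are proved in Section~\ref{sec:main-proof}.

\subsection{What is borrowed from square tableaux}\label{sec:borrowed}

Suppose for a moment that $n$ is fixed and $L\to0$. Then the weights become uniformly distributed on the polytope $\{G\le L\}$. By Stanley's transfer map \cite{Sta}, the ranks of the passage times from $(1,1)$ to all the sites form a uniformly random square Young tableau, and the geodesic read backwards is a reverse jeu de taquin path. Ma\'slanka and \'Sniady \cite{MS}, building on \cite{RS}, proved that such paths converge to random meridians. The semicircle above appears in their theorem.

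We take from them the plan of the proof. The position of the tagged object, the \emph{surfer}, is measured by its quantile in the one-point law, the \emph{longitude}. Many auxiliary objects, the \emph{multisurfers}, are put on the same environment, the \emph{water}. Their collective position is not random, so they serve as a frame of reference. Planarity restricts overtaking, and this forces the longitude to be conserved.

For $\ell>0$ the tableau is not uniform, and the tools of \cite{MS} (invariance under promotion, Pieri tableaux, characters of the symmetric groups) are no longer available. Our multisurfers are the sites of almost optimal paths, and their law of large numbers comes from log-concavity. The one-point law, which in \cite{MS} was known in advance, has to be found. An exact formula for the location of the geodesic was given by Liu \cite{Liu}. We derive a different identity, in terms of a corner of a random projection, which is suited to the lower tail.

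\subsection{The content of the paper}

Section~\ref{sec:longitude} defines the longitude and the meridians, and states our third result, on almost optimal paths. Section~\ref{sec:prelim} lists the facts which we quote. In Section~\ref{sec:surfing} we state three intermediate propositions and explain how they fit together.

Sections~\ref{sec:matrix}--\ref{sec:flux} compute the one-point law. Section~\ref{sec:cloud} proves the law of large numbers for the multisurfers. Section~\ref{sec:conservation} shows that the longitude is conserved, and Section~\ref{sec:main-proof} completes the proofs.

\section{The longitude and the meridians}\label{sec:longitude}

\subsection{Three functions on a strip}

Let $\Strip^\pm=\{w\in\C:0<\pm\Im w<\pi\}$. We put
\[
u=u(w)=\frac{\sinh w}{\sinh\beta},\qquad R=R(w)=\frac{\cosh w}{\cosh\beta},\qquad\text{so that}\quad R^2-1=\kappa^2(u^2-1).
\]
Note that $\pm\Im u>0$ on $\Strip^\pm$. For $(x,y)\in(0,1)^2$ let $X=2x-1$ and $Y=2y-1$, and define
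\begin{align*}
T(w)&=2\kappa+\frac{X+R}{1+u}+\frac{Y-R}{1-u},\\
S(w;t)&=(2\kappa-t)u+X\log(1+u)-Y\log(1-u)+2R+\log\frac{1-R}{1+R},\\
K(w;t)&=(2\kappa-t)\frac{u^2}{2}+(X-Y)u-X\log(1+u)-Y\log(1-u)\\
&\qquad+uR+\Big(\kappa+\frac1\kappa\Big)w+\log\frac{\sinh(\beta-w)}{\sinh(\beta+w)}.
\end{align*}
The logarithms are real on $(-\beta,\beta)$ and are continued from there to $\Strip^+$ and $\Strip^-$. Differentiation gives
\begin{equation}\label{eq:dS}
\partial_wS=(T-t)\,u',\qquad\partial_wK=(T-t)\,u\,u'.
\end{equation}

\subsection{Geographic coordinates}

We call a point $(x,y)\in(0,1)^2$ \emph{liquid} if there are $t\in(0,\ell)$ and $w\in\Strip^+$ such that
\begin{equation}\label{eq:system}
T(w)=t,\qquad\Im S(w;t)=0.
\end{equation}
For fixed $w$ these are three real linear equations in $x,y,t$. Envelope equations of a similar kind describe the limit shapes of the five-vertex model \cite{dGKW}, although we do not use that theory. For $(x,y)\in\R^2$ with $0<x+y<2$ we define the \emph{longitude}
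\[
\Psi(x,y)=\begin{cases}\dfrac{\Im K(w;t)}{4\pi r}&\text{if $(x,y)$ is liquid},\\[2ex]
\mathbf 1_{x>y}&\text{otherwise},\end{cases}
\qquad\text{and}\qquad\Psi_s(d)=\Psi\Big(\frac{s+d}2,\frac{s-d}2\Big).
\]

\begin{proposition}\label{prop:longitude}
\leavevmode
\begin{enumerate}
\item[(a)] The system \eqref{eq:system} has at most one solution, so $\Psi$ is well defined.
\item[(b)] For each $\varepsilon>0$ the map $(s,d)\mapsto\Psi_s(d)$ is Lipschitz on $[\varepsilon,2-\varepsilon]\times\R$.
\item[(c)] For $s\in(0,2)$, $\Psi_s$ is a distribution function, strictly increasing on the interval where $0<\Psi_s<1$.
\end{enumerate}
\end{proposition}

We prove this in Section~\ref{sec:flux-end}. For $\psi\in(0,1)$ and $s\in(0,2)$ we let $\Xi_\psi(s)$ be the unique $d$ with $\Psi_s(d)=\psi$, and we set $\Xi_\psi(0)=\Xi_\psi(2)=0$. Since $|\Xi_\psi(s)|\le\min(s,2-s)$, parts (b) and (c) show that $(\psi,s)\mapsto\Xi_\psi(s)$ is continuous on $(0,1)\times[0,2]$.

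\subsection{The third main result. Almost optimal paths}

The \emph{slack} of a site $v$ is
\[
\xi_v=L-(\text{the largest weight of a path through $v$}).
\]
Under $\PP_n$ all slacks are nonnegative. The geodesic visits the site with the smallest slack on each antidiagonal.

\begin{theorem}\label{thm:poisson}
Let $s\in(0,2)$. Under $\PP_n$ the points $\big((v_1-v_2)/n,\;n\xi_v\big)$, for $v\in D_{k(s)}$, converge in distribution to the Poisson process on $\R\times[0,\infty)$ whose intensity is the product of $r\,\dd\Psi_s$ and the Lebesgue measure.
\end{theorem}

The proof is given in Section~\ref{sec:cloud}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Log-concavity}

\begin{fact}[\cite{Pre}]\label{fact:prekopa}
If a random vector $\omega$ has a log-concave density and $f_1,\dots,f_m$ are convex functions, then $\PP\{f_1(\omega)\le a_1,\dots,f_m(\omega)\le a_m\}$ is a log-concave function of $(a_1,\dots,a_m)$.
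\end{fact}

\subsection{RSK and Gelfand--Tsetlin patterns}

We use the piecewise linear form of the Robinson--Schensted--Knuth correspondence.

\begin{fact}[\cite{Pak}, see also \cite{OSZ}]\label{fact:rsk}
There is a volume preserving bijection $\omega\mapsto\tau$ from the nonnegative real $p\times q$ arrays onto the nonnegative real $p\times q$ arrays which are weakly increasing in both indices, with the following properties. The entry $\tau(p,j)$ is the passage time from $(1,1)$ to $(p,j)$, for each $j$. The sum of all entries of $\omega$ equals $\tau(p,q)+\tau(p-1,q-1)+\cdots$.
\end{fact}

A \emph{Gelfand--Tsetlin pattern} with top row $\lambda=(\lambda_1\le\dots\le\lambda_N)$ is an array $(\lambda^k_p)_{1\le p\le k\le N}$ with $\lambda^N=\lambda$ and $\lambda^{k+1}_p\le\lambda^k_p\le\lambda^{k+1}_{p+1}$. Repeated values in $\lambda$ force some entries, and volume is measured in the remaining ones. We write $|\lambda^k|$ for the sum of the $k$-th row.

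\begin{fact}[\cite{GS,Bar}]\label{fact:gt}
If $U$ is a Haar unitary matrix, the eigenvalues of the top left corners of $U\diag(\lambda)U^*$ form a uniformly random pattern with top row $\lambda$. The set of these patterns has volume
\[
\Vol(\lambda)=\prod_{p<q,\ \lambda_p\ne\lambda_q}\frac{\lambda_q-\lambda_p}{q-p}.
\]
\end{fact}

\subsection{The Laguerre ensemble with a wall}

Let $\Delta$ denote the Vandermonde determinant.

\begin{fact}[{\cite[Proposition 1.4]{Joh00}}]\label{fact:johansson}
For $L'>0$ we have $\PP\{G\le L'\}=c_n\int_{[0,L']^n}\Delta(\lambda)^2e^{-\sum\lambda_p}\,\dd\lambda$, where $c_n$ does not depend on $L'$.
\end{fact}

\begin{fact}\label{fact:equilibrium}
Let $\lambda\in[0,\ell]^n$ have density proportional to $\Delta(\lambda)^2e^{-n\sum\lambda_p}$. The empirical measure of the numbers $\lambda_p-2\kappa$ converges weakly in probability to
\[
\nu(\dd\eta)=\frac{2-\eta}{2\pi\sqrt{4\kappa^2-\eta^2}}\,\dd\eta,\qquad|\eta|<2\kappa.
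\]
The mean of $\nu$ is $-\kappa^2$, and
\begin{equation}\label{eq:nu}
\int\frac{\nu(\dd\eta)}{Z-\eta}=\frac{1-f(Z)}2,\qquad\text{where}\quad f(Z)=\frac{Z-2}{\sqrt{Z^2-4\kappa^2}}.
\end{equation}
\end{fact}

This is the convergence of a log-gas to its equilibrium measure, see for example \cite{BoG}; the formula for $\nu$ appears in \cite{VMB}. To check it, note that $\nu$ is a probability measure and that the real part of \eqref{eq:nu} equals $1/2$ on all of $(-2\kappa,2\kappa)$, which is the equilibrium condition.

\section{Surfing on the weights}\label{sec:surfing}

\subsection{Two thresholds}

Let $1\le i,j\le n-1$. We say that a path passes \emph{above} the point $(i+\frac12,j+\frac12)$ if its step from $(i,j')$ to $(i+1,j')$ has $j'>j$. Equivalently, its site $v$ on $D_{i+j+1}$ has $v_1\le i$. Otherwise the path passes \emph{below}. Let $G^\uparrow$ and $G^\downarrow$ be the largest weights of the paths of these two kinds, and let
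\[
F_{i,j}(\alpha,\alpha')=\frac{\PP\{G^\uparrow\le L+\alpha/n,\ \ G^\downarrow\le L+\alpha'/n\}}{\PP\{G\le L\}}.
\]
By Fact~\ref{fact:prekopa}, $\log F_{i,j}$ is concave.

\begin{proposition}\label{prop:thresholds}
If $(i/n,j/n)\to(x,y)\in(0,1)^2$, then for all real $\alpha,\alpha'$
\[
\log F_{i,j}(\alpha,\alpha')\longrightarrow r\,\Psi(x,y)\,\alpha+r\,\big(1-\Psi(x,y)\big)\,\alpha'.
\]
\end{proposition}

\subsection{The surfer, the water and the multisurfers}

The surfer is the site of the geodesic on $D_k$. The water is the $\sigma$-field $\F_k$ generated by the weights on $D_2,\dots,D_{k-1}$. It determines the optimal route from $(1,1)$ to each site of $D_k$. The multisurfers are the sites of $D_k$ with slack of order $1/n$, and the surfer is the one with the least slack. We will show that their conditional intensity given the water is asymptotically deterministic. This has the following consequence.

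\begin{proposition}\label{prop:water}
For each $s\in(0,2)$, in $\PP_n$-probability,
\[
\sup_{d\in\R}\Big|\PP_n\big\{\Gamma_n(s)\le d\;\big|\;\F_{k(s)}\big\}-\Psi_s(d)\Big|\longrightarrow0.
\]
\end{proposition}

\subsection{The longitude is conserved}

Let $\Theta_n(s)=\Psi_s(\Gamma_n(s))$ be the longitude of the surfer.

\begin{proposition}\label{prop:conserved}
For $0<s_0<s_1<2$ we have $\E_n|\Theta_n(s_1)-\Theta_n(s_0)|\to0$.
\end{proposition}

Here is the reason. Optimal routes from $(1,1)$ do not overtake each other, so those which pass above a given point are separated from the others by a Lipschitz interface. The conditional probability, given the water, that the surfer is above the interface is a martingale. By Proposition~\ref{prop:water} this martingale is close to the longitude of the interface, which is Lipschitz in time. A Lipschitz martingale is constant, so the interface follows a meridian which the surfer cannot cross.

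\section{Two thresholds and a random matrix}\label{sec:matrix}

\subsection{The matrix}

Fix $1\le i,j\le n-1$ and put $N=i+n-j$. Split $\C^{2n}=V\oplus W$, where $W$ is spanned by the basis vectors with numbers $i+1,\dots,i+n$ and $V$ by the other $n$ basis vectors. Let $P_V,P_W$ be the orthogonal projections.

Consider the unitarily invariant measure on the Hermitian $2n\times2n$ matrices with eigenvalues $0$ and $\ell$, each of multiplicity $n$. Let $A$ be a random matrix whose density with respect to this measure is proportional to $\exp(-n\tr P_VA)$. Let $B$ be the top left $N\times N$ corner of $A$, with eigenvalues $\lambda_1\le\dots\le\lambda_N$. Let $\Pi$ be the spectral projection of $B$ corresponding to $\lambda_1,\dots,\lambda_i$. Functions of $B$ are extended by zero to $\C^{2n}$.

\begin{proposition}\label{prop:exact}
For $\alpha\ge0$,
\begin{equation}\label{eq:exact}
F_{i,j}(\alpha,0)=\E\Bigg[\exp\Big(-\frac\alpha n\tr P_W\Pi\Big)\prod_{p\le i<q}\Big(1+\frac{\alpha}{n^2(\lambda_q-\lambda_p)}\Big)\Bigg].
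\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:exact}}

We cut the square in two and apply RSK to both parts. Cutting along a line is a familiar step in the study of joint laws of passage times, see \cite{Joh19,Dau}.

\begin{proof}
Apply Fact~\ref{fact:rsk} to the weights with $v_1\le i$ and call the result $\tau$. Rotate the block $v_1>i$ by a half turn, apply Fact~\ref{fact:rsk}, rotate back and call the result $\hat\tau$. Then $\hat\tau(i+1,j')$ is the passage time from $(i+1,j')$ to $(n,n)$. Put $\theta=\tau/n$ on the first block and $\theta=\ell-\hat\tau/n$ on the second one. The array $\theta$ is weakly increasing in each block. With $a=\alpha/n^2$, the event in the numerator of $F_{i,j}(\alpha,0)$ reads
\begin{equation}\label{eq:rungs}
\theta(i,j')\le\theta(i+1,j')+a\,\mathbf 1_{j'>j},\qquad1\le j'\le n.
\end{equation}

Set $\lambda^k_p=\theta(p,p+n-k)$ for $1\le p\le k\le2n$, with the convention that $\theta(p,q)=0$ for $q\le0$ and $\theta(p,q)=\ell$ for $p>n$. The conditions on $\theta$, including \eqref{eq:rungs}, say that $(\lambda_p^k)$ is a Gelfand--Tsetlin pattern with top row $(0^n,\ell^n)$, with one exception: for $i\le k<N$ the inequality $\lambda_i^k\le\lambda_{i+1}^{k+1}$ is relaxed to $\lambda_i^k\le\lambda_{i+1}^{k+1}+a$. By Fact~\ref{fact:rsk} the density of the weights becomes, up to a constant factor,
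\begin{equation}\label{eq:density}
\exp\big(-n|\lambda^i|\big)\,\exp\big(-n(n\ell-|\lambda^{n+i}|)\big).
\end{equation}
On the corners of $A$ this expression equals $\exp(-n\tr P_VA)$. Hence, by Fact~\ref{fact:gt}, under $\PP_n$ the row $\lambda^N$ is distributed as the spectrum of $B$.

Note that $i<N<n+i$. The conditions on the rows $N,\dots,2n$ do not involve $a$. Fix these rows, write $\lambda=\lambda^N$, and subtract $a$ from each entry $\lambda_p^k$ with $p\le i$ and $k\le N$. The rows $1,\dots,N$ become an ordinary pattern with top row
\[
\lambda^{(a)}=(\lambda_1-a,\dots,\lambda_i-a,\lambda_{i+1},\dots,\lambda_N).
\]
For almost every $\lambda$ the only repetitions in $\lambda$ are the $(i-j)_+$ zeros, which have indices below $i$, and the $(i-j)_+$ entries $\ell$, which have indices above $n$. So $\lambda$ and $\lambda^{(a)}$ force the same entries, namely those fixed by our convention. By Fact~\ref{fact:gt}, the integral of the first factor of \eqref{eq:density} over the rows $1,\dots,N-1$ is therefore
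\[
\mathcal Z_a(\lambda)=e^{-nia}\,\Vol(\lambda^{(a)})\int_{U(N)}\exp\big(-n\tr P_VU\diag(\lambda^{(a)})U^*\big)\,\dd U,
\]
and $F_{i,j}(\alpha,0)=\E[\mathcal Z_a(\lambda)/\mathcal Z_0(\lambda)]$.

The ratio $\Vol(\lambda^{(a)})/\Vol(\lambda)$ is the product in \eqref{eq:exact}. The second factor of \eqref{eq:density} is unchanged when $A$ is conjugated by $U(N)$. Hence, given $\lambda$, we have $B=U\diag(\lambda)U^*$, where $U$ has density proportional to $\exp(-n\tr P_VB)$. Since $U\diag(\lambda^{(a)})U^*=B-a\Pi$, the rest of $\mathcal Z_a/\mathcal Z_0$ is the conditional expectation of
\[
\exp(-nia+na\tr P_V\Pi)=\exp(-na\tr P_W\Pi).\qedhere
\]
\end{proof}

\section{The spectrum of the corner}\label{sec:spectrum}

In this section $(x,y)\in(0,1)^2$, and constants $C$ depend only on $\ell$.

\subsection{The roots of $T(w)=z$}

As a function of $\zeta=e^w$, $T$ is rational of degree four with real coefficients. Its poles, and the residues of $T\,\dd u$ there, are
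\begin{equation}\label{eq:poles}
\begin{array}{c|cccc}
w&-\beta&\beta&\mathrm i\pi+\beta&\mathrm i\pi-\beta\\\hline
u&-1&1&-1&1\\
\text{residue}&2x&2(1-y)&-2(1-x)&-2y.
\end{array}
\end{equation}
As $\Re w\to\pm\infty$ we have $R/u=\pm\kappa+O(u^{-2})$. Hence, uniformly in $(x,y)$,
\begin{equation}\label{eq:ends}
T=2\kappa\pm2\kappa+\frac{2(x-y)}{u}+O(u^{-2}).
\end{equation}
In particular $u$ is bounded on the roots of $T(w)=z$ as long as $z$ stays away from $0$ and $\ell$. We call $(-\beta,\beta)$ and $\mathrm i\pi+(-\beta,\beta)$ the \emph{middle segments}.

\begin{lemma}\label{lem:roots}
\leavevmode
\begin{enumerate}
\item[(a)] For $\Im z>0$ the equation $T(w)=z$ has exactly two roots $w_1(z),w_2(z)$ in $\Strip^-$. As $z\to\infty$ they tend to $-\beta$ and $\beta$.
\item[(b)] Let $t\in(0,\ell)$. As $z\to t$ from the upper half-plane, one of these roots tends to a point of $(-\beta,\beta)$. The other one tends to a point which we denote by $\overline{w(t)}$, where $0\le\Im w(t)\le\pi$.
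\item[(c)] If $T(w)=t\in(0,\ell)$ has a root in $\Strip^+$, then this root is simple and equal to $w(t)$, and
\[
|u(w(t))|\le\frac{C}{\sqrt{t(\ell-t)}},\qquad|x-y|\le C\sqrt{t(\ell-t)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\Im z>0$ no root has $\zeta\in\R\cup\{\infty\}$, so the number of roots in $\Strip^-$ does not depend on $z$. For large $z$ there is one root near each pole, and by \eqref{eq:poles} exactly those near $\mp\beta$ have $\Im u<0$. This proves (a).

On $(-\beta,\beta)$ the function $T$ runs from $+\infty$ to $-\infty$. So at some point $w_0$ of this segment $T(w)-t\sim-c(w-w_0)^m$ with $c>0$ and $m$ odd. For $z=t+\mathrm i\varepsilon$ this gives a root near $w_0$ with $\arg(w-w_0)$ close to $-\pi/(2m)$, hence in $\Strip^-$. Together with the continuity of the roots this proves (b).

On the other middle segment $T$ also takes all real values. Thus two of the four roots $\zeta$ are real, with moduli between $e^{-\beta}$ and $e^\beta$. A root in $\Strip^+$ and its conjugate account for the other two, which gives the first claim of (c). After clearing denominators, $T=t$ becomes
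\[
(t-\ell)\zeta^4+4(y-x)\sinh\beta\;(\zeta^3-\zeta)+c'\zeta^2+t=0
\]
with some real $c'$. The product of the roots shows that the ratio of $|e^{w(t)}|^2$ to $t/(\ell-t)$ lies between $e^{-2\beta}$ and $e^{2\beta}$. So all four roots and their inverses are at most $C/\sqrt{t(\ell-t)}$ in modulus, which bounds $u$. The sum of the roots is $4(y-x)\sinh\beta/(\ell-t)$ and the sum of their inverses is $4(y-x)\sinh\beta/t$. This bounds $|x-y|$.
\end{proof}

We write $u_1=u(w_1(z))$ and $u_2=u(w_2(z))$. Symmetric analytic functions of the pair $w_1,w_2$ are analytic in $z$, $x$ and $y$.

\subsection{The limit measures}

\begin{proposition}\label{prop:spectrum}
Let $(i/n,j/n)\to(x,y)$. The random measures $\frac1n\tr P_V\mathbf 1_{(\cdot)}(B)$ and $\frac1n\tr P_W\mathbf 1_{(\cdot)}(B)$ converge weakly in probability to measures $\mu_V$ and $\mu_W$ on $[0,\ell]$, of masses $x$ and $1-y$. Their Stieltjes transforms $g_V(z)=\int(z-\lambda)^{-1}\mu_V(\dd\lambda)$ and $g_W(z)$ are given by
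\begin{equation}\label{eq:g}
4g_V=(1+u_1)(1+u_2),\qquad4g_W=-(1-u_1)(1-u_2).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Reduction to $2\times2$ blocks.} The law of $A$ is invariant under $U(V)\times U(W)$. Since $A^2=\ell A$, the matrix $A$ is conjugate under this group to a matrix $A_0$ such that $A_0-2\kappa$ is a direct sum of $n$ blocks
\[
\begin{pmatrix}\eta&\sqrt{4\kappa^2-\eta^2}\\\sqrt{4\kappa^2-\eta^2}&-\eta\end{pmatrix},
\]
each with the first coordinate in $V$ and the second in $W$. The numbers $\eta+2\kappa$ are the eigenvalues of the compression of $A$ to $V$. Under the invariant measure they form the Jacobi ensemble with density proportional to $\Delta^2$ on $[0,\ell]^n$ \cite{Col}. So for $A$ they have the law from Fact~\ref{fact:equilibrium}.

We may therefore assume that $A_0$ is deterministic, that the empirical measure of the numbers $\eta$ tends to $\nu$, and that $B$ is the compression of $A_0$ to the sum of independent uniformly random subspaces of $V$ and $W$, of dimensions $i$ and $n-j$.

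For $\Im z>0$ let $\Res=(z-B)^{-1}$, extended by zero, and let $\hat g_V=\frac1n\tr P_V\Res$. As a function on $U(V)\times U(W)$, $\hat g_V$ is $O(n^{-1/2})$-Lipschitz in the Hilbert--Schmidt norm. By the concentration of the Haar measure \cite[Corollary 17]{MM} its variance tends to zero. The same holds for $W$. It is thus enough to prove \eqref{eq:g} for each subsequential limit $(\mu_V,\mu_W)$ of the expected measures.

\medskip
\emph{Subordination.} We use the invariance method of Pastur and Vasilchuk \cite{PV}. An infinitesimal rotation of the random subspace of $V$ gives
\[
\E\big([M,\Res]-\Res[M,A_0]\Res\big)=0
\]
for anti-Hermitian $M$ acting on $V$, and by linearity for all $M$ acting on $V$. Take $M=e_pe_q^*$, multiply on the left by $e_qe_p^*$, and sum over $e_p,e_q$ in an orthonormal basis of $V$. Since $\frac1n\tr P_V\Res A_0=z\hat g_V-i/n$, we get
\[
\E\big[(1-i/n+z\hat g_V)P_V\Res-\hat g_VP_VA_0\Res-\hat g_VP_V\big]=0.
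\]
We replace $\hat g_V$ by $g_V\neq0$, divide by $g_V$, and add the analogous identity for $W$. This gives $(\Omega-A_0)\,\E\Res=1+o(1)$ in the operator norm, where $\Omega=2\kappa+(\sigma-\delta)P_V+(\sigma+\delta)P_W$ and
\begin{equation}\label{eq:subordination}
\sigma-\delta=z-2\kappa+\frac{1-x}{g_V},\qquad\sigma+\delta=z-2\kappa+\frac{y}{g_W}.
\end{equation}
Since $\Im\Omega\ge\Im z$, the matrix $\Omega-A_0$ has a bounded inverse. Inverting it block by block and taking traces, we obtain
\begin{equation}\label{eq:blocks}
g_V+g_W=\int\frac{2\sigma\;\nu(\dd\eta)}{\sigma^2-\delta^2-4\kappa^2-2\delta\eta},\qquad
g_V-g_W=\int\frac{2(\delta+\eta)\;\nu(\dd\eta)}{\sigma^2-\delta^2-4\kappa^2-2\delta\eta}.
\end{equation}

\medskip
\emph{Solving the equations.} By analyticity it suffices to treat large imaginary $z$. Then $g_V\sim x/z$ and $g_W\sim(1-y)/z$, so $\sigma-\delta\sim z/x$ and $\sigma+\delta\sim z/(1-y)$. We have $\delta\ne0$. This is clear if $x\ne1-y$. If $x=1-y$ and $\delta=0$, then \eqref{eq:subordination} gives $g_V=g_W$, which contradicts \eqref{eq:blocks} because $\nu$ has nonzero mean.

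Put $Z=(\sigma^2-\delta^2-4\kappa^2)/(2\delta)$, which is large, and $f=f(Z)$. By \eqref{eq:nu}, the equations \eqref{eq:blocks} become
\begin{equation}\label{eq:blocks2}
2\delta(g_V+g_W)=(1-f)\sigma,\qquad2\delta(g_V-g_W)=(1-f)(Z+\delta)-2.
\end{equation}
For the rest of the proof we \emph{define} $u_1,u_2$ by \eqref{eq:g}, that is, as the roots of
\[
u^2-2(g_V+g_W)u+2(g_V-g_W)-1,
\]
with $u_1\to-1$ and $u_2\to1$ as $z\to\infty$. By \eqref{eq:blocks2}, both satisfy
\[
\delta u^2+f\sigma u+Z-2=\sigma u+f(Z+\delta).
\]
Let $b=f\sigma+\delta u$. Using $f^2(Z^2-4\kappa^2)=(Z-2)^2$ and the definition of $Z$, one checks coefficient by coefficient that
\[
(\delta u^2+f\sigma u+Z-2)^2-\big(\sigma u+f(Z+\delta)\big)^2=(u^2-1)b^2-4ub-4\kappa^2u^2.
\]
So the right-hand side vanishes at $u=u_1$. Let $b_1=f\sigma+\delta u_1$ and define $R_1$ by $1+R_1=b_1(u_1^2-1)/(2u_1)$. Then
\[
R_1^2-1=\kappa^2(u_1^2-1),\qquad b_1=\frac{1+R_1}{1+u_1}-\frac{1+R_1}{1-u_1}.
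\]
On the other hand $\delta(u_1+u_2)=(1-f)\sigma$, so $b_1=\sigma-\delta u_2$. Adding the equations \eqref{eq:subordination} with the weights $(1+u_2)/2$ and $(1-u_2)/2$, we find
\[
b_1=z-2\kappa+\frac{2(1-x)}{1+u_1}-\frac{2y}{1-u_1}.
\]
The two expressions for $b_1$ give
\[
z=2\kappa+\frac{X+R_1}{1+u_1}+\frac{Y-R_1}{1-u_1}.
\]
The same holds with the index $2$. As $1+u_1\sim2x/z$ and $u_2-1\sim2(1-y)/z$, these equations force $R_1,R_2\to1$. Hence $(u_1,R_1)$ and $(u_2,R_2)$ are the values of $(u,R)$ at roots of $T(w)=z$ near $-\beta$ and $\beta$. These roots are $w_1(z)$ and $w_2(z)$.
\end{proof}

\section{Proof of Propositions~\ref{prop:longitude} and~\ref{prop:thresholds}}\label{sec:flux}

\subsection{Cutting the spectrum}

Let $\mu=\mu_V+\mu_W$. Its Stieltjes transform is $g=(u_1+u_2)/2$. By \eqref{eq:ends} and Lemma~\ref{lem:roots}, on $(0,\ell)$ the measure $\mu$ has the density $\frac1{2\pi}\Im u(w(t))$, which is bounded on compact subintervals uniformly in $(x,y)$. For $t\in(0,\ell)$ we put
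\[
H(t)=\mu[0,t]-x,\qquad
J(t)=\iint_{\lambda\le t<\lambda'}\frac{\mu(\dd\lambda)\,\mu(\dd\lambda')}{\lambda'-\lambda}-\mu_W[0,t]+\frac{H(t)}2.
\]
A zero of $H$ separates, in the limit, the lowest $i$ eigenvalues of $B$ from the others.

\begin{lemma}\label{lem:zero}
For each $\varepsilon>0$ there is $t_0>0$ such that, whenever $\varepsilon\le x+y\le2-\varepsilon$, the function $H$ has a zero and all its zeros lie in $[t_0,\ell-t_0]$.
\end{lemma}

\begin{proof}
Let $z\to0$. By \eqref{eq:ends}, along a root with $u\to\infty$ we have $zu\to2(x-y)$, and for $x\ne y$ there is only one such root. So the atom $\mu\{0\}=\lim zg(z)$ is at most $(x-y)_+$. The same holds for $\mu\{\ell\}$. By Lemma~\ref{lem:roots}(c), for $t\le\ell/2$,
\[
H(t)\le-\min(x,y)+C\sqrt t\;\mathbf 1_{|x-y|\le C\sqrt t}.
\]
If $x+y\ge\varepsilon$, this is negative for all $t$ below a threshold which depends only on $\varepsilon$ and $\ell$. Since $H(t)=1-y-\mu(t,\ell]$, the same argument shows that $H>0$ near $\ell$. Finally, $H$ is continuous.
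\end{proof}

\begin{lemma}\label{lem:action}
For $t\in(0,\ell)$,
\begin{equation}\label{eq:action}
H(t)=-\frac{\Im S(w(t);t)}{2\pi},\qquad J(t)=\frac{\Im K(w(t);t)}{4\pi},
\end{equation}
where on the boundary of $\Strip^+$ we take the limits from within $\Strip^+$. For $t,t'\in[t_0,\ell-t_0]$, the quantities $H(t)$ and $J(t)$ are $C'$-Lipschitz in $(x,y)$, and
\begin{equation}\label{eq:JH}
|J(t)-J(t')|\le C'\,|H(t)-H(t')|,
\end{equation}
where $C'$ depends only on $t_0$ and $\ell$.
\end{lemma}

\begin{proof}
For $\Im z>0$ let $\mathbf S(z)=S(w_1;z)+S(w_2;z)$ and $\mathbf K(z)=K(w_1;z)+K(w_2;z)$. By \eqref{eq:dS}, the roots $w_1,w_2$ are critical points of $S$ and $K$. Together with \eqref{eq:g} this gives
\begin{equation}\label{eq:derivatives}
\mathbf S'=-(u_1+u_2)=-2g,\qquad\mathbf K'=-\frac{u_1^2+u_2^2}{2}=-2g^2-4g_W+2g-1.
\end{equation}
For a large negative $z_0$ the root $w_2$ lies in $(-\beta,\beta)$, while $w_1$ lies to the left of $-\beta$ and is reached from below. By \eqref{eq:poles}, $\Im\mathbf S(z_0)=-2\pi x$ and $\Im\mathbf K(z_0)=2\pi x$.

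Integrate \eqref{eq:derivatives} from $z_0$ to $t$ along an arc in the upper half-plane which arrives vertically. On this arc $\int|z-\lambda|^{-1}\mu(\dd\lambda)$ grows at most logarithmically, so Fubini's theorem applies. We have $\Im\int\dd z/(z-\lambda)=-\pi\mathbf 1_{\lambda<t}$, and by partial fractions
\[
\Im\int g^2\,\dd z=2\pi\iint_{\lambda\le t<\lambda'}\frac{\mu(\dd\lambda)\,\mu(\dd\lambda')}{\lambda'-\lambda}.
\]
It follows that $\Im\mathbf S(t+\mathrm i0)=2\pi H(t)$ and $\Im\mathbf K(t+\mathrm i0)=-4\pi J(t)$. Since $S$ and $K$ are real on $(-\beta,\beta)$, Lemma~\ref{lem:roots}(b) and reflection give \eqref{eq:action}.

The derivatives of $\mathbf S$ and $\mathbf K$ in $x$ and $y$ may also be computed with $w_1,w_2$ held fixed. They are linear combinations, with constant real coefficients, of $u_m$ and $\log(1\pm u_m)$ for $m=1,2$. As $\Im u_m<0$, the logarithms have imaginary parts at most $\pi$ in modulus. For $z$ near $[t_0,\ell-t_0]$ the numbers $u_m$ are bounded. This proves the Lipschitz property.

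Finally, by \eqref{eq:derivatives}, $H$ and $J$ are Lipschitz in $t\in[t_0,\ell-t_0]$, and almost everywhere
\[
H'=\frac{\Im u}{2\pi}\ge0,\qquad J'=-\frac{\Im(u^2)}{8\pi}=-\frac{\Re u}{2}\,H',\qquad\text{where }u=u(w(t)).
\]
This gives \eqref{eq:JH}.
\end{proof}

\subsection{The value at the cut}

We define $\Phi(x,y)=J(t)$, where $t$ is a zero of $H$. By \eqref{eq:JH} the choice of the zero does not matter.

\begin{lemma}\label{lem:Phi}
\leavevmode
\begin{enumerate}
\item[(a)] On the part of $(0,1)^2$ where $\varepsilon\le x+y\le2-\varepsilon$, the function $\Phi$ is Lipschitz and $|\Phi|\le C_\varepsilon\sqrt{\min(x,1-y)}$.
\item[(b)] The system \eqref{eq:system} has at most one solution. The liquid set is open, and on it $\Phi$ is real analytic and equal to $r\Psi$. At the other points $\Phi\in\{0,r\}$.
\item[(c)] $\Phi(x,y)+\Phi(y,x)=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take two points at distance $h$, with functions $H,J$ and $\tilde H,\tilde J$ and zeros $t$ and $\tilde t$. By Lemmas~\ref{lem:zero} and~\ref{lem:action},
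\[
|J(t)-\tilde J(\tilde t)|\le C'|H(\tilde t)|+C'h=C'|H(\tilde t)-\tilde H(\tilde t)|+C'h\le(C'^2+C')h.
\]
For the second claim let $m=\min(x,1-y)$. We have $\mu[0,t]=x$, $\mu(t,\ell]=1-y$ and $\mu_W[0,t]\le m$. In the double integral defining $J(t)$, the pairs with $\lambda'-\lambda\ge h$ contribute at most $m/h$. For $h\le t_0/2$ the other pairs contribute $O(h)$, because the density is bounded near $t$. We take $h=t_0\sqrt m/2$.

(b) If $(t,w)$ solves \eqref{eq:system}, then $w=w(t)$ and $H(t)=0$. The density of $\mu$ is positive near $t$, so $H$ has no other zero. This proves uniqueness, and \eqref{eq:action} gives $\Phi=r\Psi$. The root $w$ is simple and $\frac{\dd}{\dd t}\Im S(w(t);t)=-\Im u\ne0$. Hence the implicit function theorem gives openness and analyticity.

Following the imaginary axis from $0$ to $\mathrm i\pi$ in the formulas for $S$ and $K$, we find
\begin{equation}\label{eq:ipi}
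\Im S(\mathrm i\pi;t)=0,\qquad\Im K(\mathrm i\pi;t)=\pi(\kappa+1/\kappa-2)=4\pi r.
\end{equation}
By \eqref{eq:dS}, on the boundary of $\Strip^+$ both imaginary parts are constant between the poles. At each pole $\Im S$ jumps by $\pm\pi$ times a nonzero residue from \eqref{eq:poles}. So on the boundary $\Im S$ vanishes only on the middle segments, where $\Im K$ equals $0$ and $4\pi r$ respectively. If $(x,y)$ is not liquid and $H(t)=0$, then $w(t)$ lies on one of these segments. Thus $\Phi\in\{0,r\}$.

(c) The shift $w\mapsto w+\mathrm i\pi$ changes the signs of $u$ and $R$, which has the same effect on $T$ as exchanging $x$ and $y$. For $w\in\Strip^+$ put $w^*=\bar w+\mathrm i\pi\in\Strip^+$. By \eqref{eq:dS} and \eqref{eq:ipi}, with the point indicated in the subscript,
\[
\Im S_{y,x}(w^*;t)=\Im S_{x,y}(w;t),\qquad\Im K_{y,x}(w^*;t)=4\pi r-\Im K_{x,y}(w;t).
\]
So the liquid set is symmetric and (c) holds on it. It is not empty: for $x=y=\frac12$ the pair $t=2\kappa$, $w=\mathrm i\pi/2$ is a solution. By (a) and (b), the function $\Phi(x,y)+\Phi(y,x)$ is continuous on $(0,1)^2$ with values in $\{0,r,2r\}$. Hence it is constant.
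\end{proof}

\subsection{Finishing the proofs}\label{sec:flux-end}

\begin{proof}[Proof of Propositions~\ref{prop:longitude} and~\ref{prop:thresholds}]
Let $(i/n,j/n)\to(x,y)$ and $\varphi_n=\log F_{i,j}$. Rescaling the integral in Fact~\ref{fact:johansson} gives
\[
F_{i,j}(\alpha,\alpha)=\Big(1+\frac\alpha{\ell n^2}\Big)^{n^2}\,\E\exp\Big(-\frac{\alpha}{\ell n}\sum_p\lambda_p\Big),
\]
with $\lambda$ as in Fact~\ref{fact:equilibrium}. Therefore, for all real $\alpha$,
\begin{equation}\label{eq:diagonal}
\varphi_n(\alpha,\alpha)\longrightarrow\frac{\alpha}{\ell}(1-2\kappa+\kappa^2)=r\alpha.
\end{equation}

Next let $\alpha\ge0$ and let $t$ be a zero of $H$. In \eqref{eq:exact} we bound $1/(\lambda_q-\lambda_p)$ from below by its minimum with a constant $M$. By Proposition~\ref{prop:spectrum}, $B$ has $i+o(n)$ eigenvalues in $[0,t]$, in probability. So the logarithm of the truncated integrand converges in probability to
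\[
\alpha\iint_{\lambda\le t<\lambda'}\min\Big(M,\frac1{\lambda'-\lambda}\Big)\mu(\dd\lambda)\,\mu(\dd\lambda')-\alpha\,\mu_W[0,t].
\]
We apply Fatou's lemma and let $M\to\infty$. Transposing the weights shows that $F_{i,j}(0,\alpha)=F_{j,i}(\alpha,0)$. With $\Phi=\Phi(x,y)$ and Lemma~\ref{lem:Phi}(c), we conclude that
\begin{equation}\label{eq:lower}
\liminf\varphi_n(\alpha,0)\ge\Phi\alpha,\qquad\liminf\varphi_n(0,\alpha)\ge(r-\Phi)\alpha\qquad\text{for }\alpha\ge0.
\end{equation}

The matching upper bounds come from concavity. The functions $\varphi_n$ are concave and increasing in each variable, so by \eqref{eq:diagonal} they are locally bounded and have locally uniform subsequential limits. Let $\varphi$ be such a limit. A finite concave function on $\R^2$ which is affine on a line is affine, with the same slope, on all parallel lines. Hence $\varphi(\alpha,\alpha')=r\alpha'+\varphi(\alpha-\alpha',0)$. Now \eqref{eq:lower} says that $\varphi(\alpha,0)\ge\Phi\alpha$ for $\alpha$ of both signs. Since $\varphi(\alpha,0)+\varphi(-\alpha,0)\le2\varphi(0,0)=0$, equality holds. Thus
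\begin{equation}\label{eq:limit}
\varphi_n(\alpha,\alpha')\longrightarrow\Phi\alpha+(r-\Phi)\alpha'.
\end{equation}

For negative arguments, \eqref{eq:limit} says that under $\PP_n$ the variables $n(L-G^\uparrow)$ and $n(L-G^\downarrow)$ converge to independent exponential variables with rates $\Phi$ and $r-\Phi$, where rate $0$ means the value $+\infty$. So $\Phi/r$ is the limit of the probability that the geodesic passes above $(i+\frac12,j+\frac12)$. In particular, on each line $x+y=s$ the function $\Phi$ is nondecreasing in $x-y$. It equals $r/2$ for $x=y$. By Lemma~\ref{lem:Phi}(b), at a point which is not liquid we have $x\ne y$ and $\Phi=r\mathbf 1_{x>y}$. Hence $\Phi=r\Psi$ on the whole of $(0,1)^2$, and \eqref{eq:limit} is Proposition~\ref{prop:thresholds}.

Part (a) of Proposition~\ref{prop:longitude} is contained in Lemma~\ref{lem:Phi}(b). By Lemma~\ref{lem:Phi}(a) and (c), away from the corners $(0,0)$ and $(1,1)$ the function $\Psi$ is Lipschitz inside the square. It tends to $0$ at the left and top sides and to $1$ at the other two, which matches its values outside. This gives (b). On the interval where $0<\Psi_s<1$, the function $\Psi_s$ is analytic, nondecreasing and not constant. This gives (c).
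\end{proof}

\section{The distribution of the multisurfers}\label{sec:cloud}

Fix $s\in(0,2)$ and $k=k(s)$. Let $\Off_k\supset\F_k$ be the $\sigma$-field generated by the weights outside $D_k$.

\subsection{Conditional independence}

For $v\in D_k$ put
\[
c_v=\xi_v+\omega_v,\qquad\rho_v=\frac{1}{e^{c_v}-1}.
\]
The number $c_v$ is the largest value of $\omega_v$ compatible with the constraint. It is a concave function of the weights outside $D_k$. Each path visits $D_k$ once, so $G\le L$ if and only if $\omega_v\le c_v$ for all $v\in D_k$. Hence under $\PP_n$ the slacks on $D_k$ are conditionally independent given $\Off_k$, and
\begin{equation}\label{eq:slack}
\PP_n\{\xi_v<h\mid\Off_k\}=\min\big(1,(e^h-1)\rho_v\big).
\end{equation}

\begin{lemma}\label{lem:capacity}
For $h>0$ we have $\PP_n\{c_v<h\}\le4h^2(1+\E_n\rho_v)^2$.
\end{lemma}

\begin{proof}
Let $m=1+\E_n\rho_v=\E_n[(1-e^{-c_v})^{-1}]$. We may assume that $hm\le1/2$. Let $\mathbb Q$ be the law of the weights outside $v$ which has density $1/\big(m(1-e^{-c_v})\big)$ with respect to their law under $\PP_n$. This is the product exponential law restricted to the convex set on which $G\le L$ holds with $\omega_v=0$. So $\mathbb Q$ is log-concave.

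By Fact~\ref{fact:prekopa} the function $h'\mapsto\mathbb Q\{c_v\ge h'\}$ is log-concave, and it equals $1$ at $0$. If we write $\mathbb Q\{c_v\ge h\}=e^{-\chi h}$, then $\mathbb Q\{c_v\ge h'\}\le e^{-\chi h'}$ for $h'\ge h$. Therefore
\[
\frac1m=\E_{\mathbb Q}(1-e^{-c_v})\le\E_{\mathbb Q}\,c_v\le h+\frac1\chi,
\]
and so $\chi\le2m$. Finally, $\PP_n\{c_v<h\}\le mh\,\mathbb Q\{c_v<h\}\le mh\cdot\chi h\le2m^2h^2$.
\end{proof}

\subsection{The law of large numbers}

For $d\in\R\cup\{\infty\}$ let
\[
I(d)=\{v\in D_k:v_1-v_2\le dn\},\qquad Q_n(d)=\frac1n\sum_{v\in I(d)}\rho_v.
\]

\begin{lemma}\label{lem:lln}
In $\PP_n$-probability, $\max_{v\in D_k}\rho_v/n\to0$ and $Q_n(d)\to r\Psi_s(d)$ for each $d$.
\end{lemma}

\begin{proof}
Let $|d|<\min(s,2-s)$, and put $i=\lfloor(k+dn)/2\rfloor$ and $j=k-1-i$. A path meets $I(d)$ exactly when it passes above $(i+\frac12,j+\frac12)$. By \eqref{eq:slack}, for $\alpha\ge0$,
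\begin{equation}\label{eq:void}
F_{i,j}(-\alpha,0)=\E_n\prod_{v\in I(d)}\big(1-(e^{\alpha/n}-1)\rho_v\big)_+.
\end{equation}
One minus the product is at most $(e^{\alpha/n}-1)nQ_n(d)$, and is equivalent to this bound as $\alpha\downarrow0$. By Fatou's lemma, the left derivative of $\log F_{i,j}(\cdot,0)$ at $0$ is $\E_nQ_n(d)$. When concave functions converge to a linear one, their one-sided derivatives converge. So Proposition~\ref{prop:thresholds} gives
\begin{equation}\label{eq:mean}
\E_nQ_n(d)\longrightarrow r\Psi_s(d).
\end{equation}
For $d=\infty$ the same holds, with $F_{i,j}(-\alpha,-\alpha)$ on the left of \eqref{eq:void}.

As $\Psi_s$ is continuous, \eqref{eq:mean} implies that $\max_v\E_n\rho_v=o(n)$, while $\sum_v\E_n\rho_v=O(n)$. Since $\rho_v<1/c_v$, Lemma~\ref{lem:capacity} gives
\[
\PP_n\Big\{\max_v\rho_v\ge\varepsilon n\Big\}\le\frac4{\varepsilon^2n^2}\sum_v(1+\E_n\rho_v)^2\longrightarrow0.
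\]
So for $\alpha=1$ the product in \eqref{eq:void} equals $e^{-Q_n(d)}+o(1)$ in probability. With $q=r\Psi_s(d)$ we now have both $\E_ne^{-Q_n(d)}\to e^{-q}$ and $\E_nQ_n(d)\to q$. Thus
\[
\E_n\Big[e^{-Q_n(d)}-e^{-q}+e^{-q}\big(Q_n(d)-q\big)\Big]\longrightarrow0.
\]
By strict convexity the expression in brackets is nonnegative, and it is bounded away from zero when $Q_n(d)$ is bounded away from $q$. Hence $Q_n(d)\to q$ in probability. The remaining values of $d$ follow by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson} and Proposition~\ref{prop:water}]
Given $\Off_k$, the points in Theorem~\ref{thm:poisson} are independent. By \eqref{eq:slack} and Lemma~\ref{lem:lln}, the largest conditional probability that a given one of them falls in $\R\times[0,\alpha)$ tends to zero. The conditional mean of their number in $(-\infty,d]\times[0,\alpha)$ tends to $r\Psi_s(d)\alpha$. Both limits hold in probability, so the Poisson limit theorem gives Theorem~\ref{thm:poisson}.

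For the same reason, the conditional law given $\Off_k$ of the pair
\[
\Big(\min_{v\in I(d)}n\xi_v,\ \min_{v\in D_k\setminus I(d)}n\xi_v\Big)
\]
converges in probability to the law of independent exponential variables with rates $r\Psi_s(d)$ and $r(1-\Psi_s(d))$. We have $\Gamma_n(s)\le d$ exactly when the first minimum is the smaller one. Hence $\PP_n\{\Gamma_n(s)\le d\mid\Off_k\}\to\Psi_s(d)$ in $L^1$. Taking the conditional expectation given $\F_k$ preserves this convergence. It is uniform in $d$ because both sides are distribution functions and $\Psi_s$ is continuous.
\end{proof}

\section{Proof of Proposition~\ref{prop:conserved}}\label{sec:conservation}

Fix $0<s_0<s_1<2$ and $\psi\in(0,1)$, and let $k_0=k(s_0)$.

\subsection{No overtaking}

Almost surely the optimal route from $(1,1)$ to each site is unique. We call a site of $D_k$, $k\ge k_0$, \emph{blue} if its optimal route meets $D_{k_0}$ at a site $v$ with $v_1-v_2\le n\Xi_\psi(s_0)$. The boundary of the blue set is a competition interface in the sense of \cite{FP}.

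\begin{lemma}\label{lem:interface}
There are $\F_k$-measurable integers $\phi_k$, for $k_0\le k\le2n$, such that $v\in D_k$ is blue if and only if $v_1-v_2\le\phi_k$. They satisfy $|\phi_{k+1}-\phi_k|=1$ and $\phi_{k_0}=n\Xi_\psi(s_0)+O(1)$.
\end{lemma}

\begin{proof}
The colours on $D_k$ are $\F_k$-measurable, and each site of $D_{k+1}$ has the colour of one of its neighbours in $D_k$. Choose $\phi_{k_0}$ with parity opposite to that of $k_0$, and suppose that $\phi_k$ has been constructed. The sites of $D_{k+1}$ with $v_1-v_2\le\phi_k-2$ are blue, and those with $v_1-v_2\ge\phi_k+2$ are not. We put $\phi_{k+1}=\phi_k+1$ if $D_{k+1}$ has a blue site with $v_1-v_2=\phi_k$, and $\phi_{k+1}=\phi_k-1$ otherwise.
\end{proof}

\subsection{The interface follows a meridian}

\begin{proof}[Proof of Proposition~\ref{prop:conserved}]
Let $E=\{\Theta_n(s_0)\le\psi\}=\{\Gamma_n(s_0)\le\Xi_\psi(s_0)\}$. Every initial part of the geodesic is an optimal route. Hence
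\begin{equation}\label{eq:event}
E=\{\Gamma_n(s)\le\phi_{k(s)}/n\}\qquad\text{for all }s\ge s_0.
\end{equation}
Consider the martingale $M_s=\PP_n(E\mid\F_{k(s)})$. The convergence in Proposition~\ref{prop:water} is uniform in $d$, so we may substitute the $\F_{k(s)}$-measurable value $d=\phi_{k(s)}/n$. For each $s\in[s_0,s_1]$ we get
\[
M_s-\Psi_s\big(\phi_{k(s)}/n\big)\longrightarrow0\qquad\text{in }L^2.
\]
In particular $M_{s_0}\to\psi$.

Divide $[s_0,s_1]$ into $m$ equal parts. By Proposition~\ref{prop:longitude}(b) and Lemma~\ref{lem:interface}, the increment of $M$ over each part has $L^2$ norm at most $C/m+o(1)$, where $C$ does not depend on $m$. The increments are orthogonal, so
\[
\limsup_{n\to\infty}\E_n(M_{s_1}-M_{s_0})^2\le C^2/m.
\]
Since $m$ is arbitrary, $M_{s_1}\to\psi$ in probability. By Proposition~\ref{prop:longitude}(c) it follows that $\phi_{k(s_1)}/n\to\Xi_\psi(s_1)$ in probability.

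The limit law of $\Gamma_n(s_1)$ has no atoms. So by \eqref{eq:event} the symmetric difference of the events $\{\Theta_n(s_0)\le\psi\}$ and $\{\Theta_n(s_1)\le\psi\}$ has probability tending to zero. The integral of this probability over $\psi\in(0,1)$ is $\E_n|\Theta_n(s_1)-\Theta_n(s_0)|$, and dominated convergence finishes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:midpoint}}\label{sec:main-proof}

\subsection{The whole geodesic}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:water}, the distribution function of $\Gamma_n(s)$ converges to the continuous function $\Psi_s$. So each $\Theta_n(s)$ is asymptotically uniform on $(0,1)$. Let $\psi_n=\Theta_n(1)$ if this number lies in $(0,1)$, and $\psi_n=\frac12$ otherwise.

Fix $s\in(0,2)$. With probability tending to one, $0<\Theta_n(s)<1$ and hence $\Gamma_n(s)=\Xi_{\Theta_n(s)}(s)$. The map $(\psi,s)\mapsto\Xi_\psi(s)$ is uniformly continuous on $[\eta,1-\eta]\times[0,2]$ for each $\eta>0$, and $\PP_n\{\psi_n\notin[\eta,1-\eta]\}\to2\eta$. Proposition~\ref{prop:conserved} therefore gives $\Gamma_n(s)-\Xi_{\psi_n}(s)\to0$ in probability.

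This holds simultaneously for all $s$ in a finite net of $[0,2]$. The same uniform continuity and the bound $|\Gamma_n(s)-\Gamma_n(s')|\le|s-s'|+1/n$ extend it to the supremum over $s$.
\end{proof}

\subsection{The midpoint}

\begin{proof}[Proof of Theorem~\ref{thm:midpoint}]
We have to compute $\Psi_1$. On the line $x+y=1$ we have $X=d$ and $Y=-d$. For $|d|<\sqrt{1-\kappa^2}=1/\cosh\beta$ take $t=2\kappa$ and $w=\mathrm i\vartheta$, where $\vartheta\in(0,\pi)$ and $\cos\vartheta=-d\cosh\beta$. Then
\[
R=-d,\qquad u=\mathrm ih,\qquad\text{where }h=\frac{\sqrt{1-\kappa^2-d^2}}{\kappa}.
\]
So $T(w)=2\kappa$ and $\Im S=d\,\Im\log(1-u^2)=0$, that is, $(t,w)$ solves \eqref{eq:system}. Since $t$ is constant and $\partial_wK=0$ at this point,
\[
4\pi r\,\Psi_1'(d)=\Im\Big(2u-\log\frac{1+u}{1-u}\Big)=2(h-\arctan h).
\]
This is the stated density. At the two ends of the interval $\vartheta$ tends to $0$ and $\pi$. By \eqref{eq:ipi}, $\Psi_1$ tends there to $0$ and $1$, so there is no further mass.
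\end{proof}

\subsection{Other models}

We have treated only exponential weights in a square. The exact identity of Section~\ref{sec:matrix} depends on the exponential law, and the algebra of Section~\ref{sec:spectrum} uses the equality of the sides. We make no claim about other weights, or about the Poissonian model of \cite{DZ}, in which the geodesic is not unique.

\end{document}
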